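\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\renewcommand{\thesection}{\Roman{section}}
\renewcommand{\thesubsection}{\Alph{subsection}}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\arabic{section}.\arabic{equation}}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Proclaim}[2]{\medbreak\noindent{\bf #1} {\it #2}\par\medbreak}
\newcommand{\Proof}{\noindent{\it Proof.} }
\newcommand{\QED}{\hfill$\square$\medbreak}

\begin{document}

\title{Conserved quantities of $N\ge3$ particles\\ with central pair interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
All first integrals polynomial in the momenta are determined for $N\ge3$ particles in dimension $d\ge3$ interacting through a smooth central pair potential $V(r)$. The masses and the nonzero coupling constants are arbitrary, and there is no bound on the degree of the integral. If $r^2V(r)$ is not a polynomial in $r^2$, every such integral is a polynomial in the energy, momentum, angular momentum and centre-of-mass integrals. For the inverse square potential, Jacobi's two integrals must be added and no others. This extends the polynomial case of the Bruns--Painlev\'e theorem from Newton's law to every nonconstant potential that grows more slowly than $r^2$. The same classification holds for the differential operators commuting with the Schr\"odinger operator. In particular, the Coulomb Hamiltonian of an atom with two or more electrons has no analog of the Runge--Lenz vector, of any order. The proof factorizes the leading term of an integral as a generalized Killing tensor and then descends on its weight.
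\end{abstract}

\section{Introduction}

A system of particles with central pair forces conserves energy, momentum and angular momentum, and its centre of mass moves uniformly. Further integrals polynomial in the momenta are known in special situations, notably the Runge--Lenz vector for two bodies and the Calogero--Moser integrals for bodies on a line \cite{Moser}. For three or more bodies in space none are expected, apart from those of a few special forces. This expectation underlies both statistical mechanics and the labelling of atomic states.

The basic result concerns Newton's law. Bruns \cite{Bruns} showed that the algebraic integrals of the three-body problem are functions of the classical ones. His argument was corrected by Poincar\'e \cite{Poincare}, extended by Painlev\'e \cite{Painleve} to integrals algebraic in the velocities alone, and given a complete proof for any number of bodies by Julliard-Tosel \cite{JT}. Differential Galois theory excludes meromorphic integrability for Newton's law and for other integer power laws \cite{MRS,MP}. These arguments depend on the potential being algebraic and homogeneous. For potentials of finite range, Gurevich and Suhov \cite{GS} studied the additive integrals, which are defined for all particle numbers at once. Polynomial integrals of hard-ball systems are surveyed in \cite{Kozlov}, and those of certain quantum systems are treated in \cite{KT}. We know of no classification for a fixed number of particles with a general force law, nor of one for the quantum Coulomb problem.

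In this paper we give such a classification. The method is adapted from the one used by Anco and Pohjanpelto \cite{AP} for the conserved currents of massless fields. In their work the highest order terms of an adjoint symmetry are Killing spinors, and these factorize into twistors. The factorization allows the highest order terms to be matched by known solutions, which are subtracted to lower the order. For particles, the pair $(q-tp,p)$ takes the place of the twistor, and every polynomial in it is a possible leading term. The main task is to find which of these polynomials survive the interaction. For Newton's law in classical mechanics we recover the polynomial case of the Bruns--Painlev\'e theorem, which we do not claim as new.

The results and the method are stated in Sec.~II. In Sec.~III we find the conditions that a single pair of particles imposes on a leading term, and in Sec.~IV we combine them to prove the classification. Particular potentials and the need for the hypotheses are discussed in Sec.~V. Some open cases are listed in Sec.~VI.

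\section{Method and main results}

Consider $N\ge3$ particles with masses $m_i>0$ and positions $r_i\in\R^d$, $d\ge3$. The potential energy is
\[
U=\sum_{i<j}g_{ij}V(|r_i-r_j|),
\]
where $V$ is smooth on $(0,\infty)$ and all $g_{ij}\ne0$. Let $\cQ$ be the set of configurations without collisions.

In the coordinates $q=(\sqrt{m_i}\,r_i)\in\R^d\otimes\R^N$ the Hamiltonian is $H=\frac12|p|^2+U$. For $e\in\R^N$, let $x_e,v_e\in\R^d$ be the contractions of $q,p$ with $e$. The unit vector $e_0$ along $(\sqrt{m_i})$ gives the centre-of-mass variables $Q=x_{e_0}$, $P=v_{e_0}$. Put $E=e_0^\perp$. Each pair $\alpha=\{i,j\}$ determines a unit vector $e_\alpha\in E$ and a constant $\kappa_\alpha>0$ with $r_i-r_j=\kappa_\alpha x_\alpha$, where $x_\alpha=x_{e_\alpha}$. Thus
\begin{equation}
U=\sum_\alpha W_\alpha(x_\alpha^2),\qquad W_\alpha(\sigma)=g_\alpha V(\kappa_\alpha\sqrt\sigma).
\end{equation}
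The mutual distances determine all scalar products of relative positions, so
\begin{equation}\label{span}
\dim E\ge2,\quad\text{no two $e_\alpha$ are parallel},\quad\text{the $e_\alpha\otimes e_\alpha$ span $S^2E$}.
\end{equation}
In particular, the graph that joins non-orthogonal vectors $e_\alpha$ is connected. Only \eqref{span} is used below. Hence one of the particles may be held fixed at the origin, in which case $Q$ and $P$ are absent.

Write $\{A,B\}=\partial_qA\cdot\partial_pB-\partial_pA\cdot\partial_qB$ and $T=\partial_t+p\cdot\partial_q$. A {\it conserved quantity} is a polynomial $F$ in $p$, with complex coefficients smooth in $q\in\cQ$ and in $t$ on an interval, that satisfies
\begin{equation}\label{det}
TF=\{U,F\}-\frac{\hbar^2}{24}\,\nabla^3U\cdot\partial_p^3F+\cdots .
\end{equation}
The right side is the Moyal bracket of $U$ and $F$, which is a finite sum. For $\hbar=0$, equation \eqref{det} says that $F$ is a first integral. For $\hbar\ne0$, it says that the differential operator with Weyl symbol $F$ commutes with $i\hbar\partial_t-\hat H$. In that case products are understood as products of operators.

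\subsection{Classification results}

Summing over an orthonormal basis $e_a$ of $E$, define
\[
L=\sum x_a\wedge v_a,\quad K_1=\sum x_a^2,\quad K_2=\sum x_a\cdot v_a,\quad K_3=\sum v_a^2 .
\]
The following integrals are classical; the last two are due to Jacobi \cite{Jacobi}. They have degree at most two in $p$, so they satisfy \eqref{det} for every $\hbar$.

\Proclaim{Proposition 2.1.}{The functions
\begin{equation}\label{galilei}
H_E=\tfrac12K_3+U,\qquad L,\qquad P,\qquad Q-tP
\end{equation}
are conserved quantities. If $V=r^{-2}$, then so are
\begin{equation}\label{jacobi}
K_2-2tH_E,\qquad K_1-2tK_2+2t^2H_E .
\end{equation}}

Our main results say that these lists are complete, both classically and quantum mechanically.

\Proclaim{Theorem 2.2.}{Suppose that $r^2V(r)$ is not a polynomial in $r^2$. Then every conserved quantity is a polynomial, with constant coefficients, in the quantities \eqref{galilei}.}

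\Proclaim{Theorem 2.3.}{If $V=r^{-2}$, every conserved quantity is a polynomial, with constant coefficients, in the quantities \eqref{galilei} and \eqref{jacobi}.}

Since an additive constant in $V$ is immaterial, the two theorems cover every nonconstant potential with $V(r)=o(r^2)$ as $r\to\infty$.

\Proclaim{Corollary 2.4.}{Let $d=3$ and let $V$ be as in Theorem~2.2. Modulo those of lower degree, the conserved quantities of degree $w$ in $p$ that do not involve $Q,P$ form a space of dimension $\lfloor(w+2)(w+4)(2w+3)/24\rfloor$.}

\subsection{Preliminaries}

It is convenient to work with {\it formal} conserved quantities. These are power series in $t$ that satisfy \eqref{det}, whose coefficients are smooth in $q$ and polynomial in $p$ of bounded degree. Assign the weights $1,-1,0$ to $p,t,q$. Each component $F_w$ of weight $w$ is then a polynomial in $t$ and $p$. If $w$ is the highest weight in $F$, equation \eqref{det} gives
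\begin{align}
TF_w&=0,\label{e0}\\
TF_{w-2}&=\{U,F_w\},\label{e1}\\
TF_{w-4}&=\{U,F_{w-2}\}-\tfrac{\hbar^2}{24}\nabla^3U\cdot\partial_p^3F_w .\label{e2}
\end{align}
Note that $T$ is a derivation of the Poisson bracket. Any equation $TG=\Phi$ can be integrated along the segment from $a$ to $b$, giving
\begin{equation}\label{two}
G(1,b,b-a)-G(0,a,b-a)=\int_0^1\Phi\big(\lambda,a+\lambda(b-a),b-a\big)\,d\lambda .
\end{equation}

Part (a) of the next lemma is the known factorization of generalized Killing tensors in flat space \cite{Thompson,Nikitin}. It plays the role that twistor factorization plays in \cite{AP}.

\Proclaim{Lemma 2.5.}{Let $G$ and $\Phi$ be polynomials in $t,p$, with $G$ of degree at most $k$ in $p$. Let $B$ be a ball in real or complex configuration space.

{\rm(a)} If $TG=0$ on $B$, then $G=\tilde f:=f(q-tp,p)$ for a polynomial $f$ of degree at most $2k$.

{\rm(b)} Suppose $\Phi$ is analytic on $B$, and $G$ has a definite weight and satisfies $TG=\Phi$ on a smaller ball $B_0\subset B$, which may be real. Then $G$ extends to an analytic solution on $B$.}

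\Proof (a) The function $G(0,a,b-a)=G(1,b,b-a)$ is a polynomial of degree at most $k$ in each of $a,b$ separately. Hence it is a polynomial in $(a,b)$. Take $f(q,p)=G(0,q,p)$.

(b) For $b\in B_0$, the function $G(1,b,b-a)$ is a polynomial in $a$, so it is determined by its values at finitely many points $a\in B_0$. By \eqref{two} these values extend analytically to $b\in B$. Having a definite weight, $G$ is determined by its restriction to $t=1$. The equation persists by the identity theorem. \QED

Since $\cQ$ is connected, \eqref{e0} gives $F_w=\tilde f$ for a single polynomial $f(q,p)$. We call $f$ the {\it leading symbol} of $F$. It is homogeneous of degree $w$ in $p$, so $w\ge0$. The derivative $-\partial_tF$ is again conserved. Hence $p\cdot\partial_qf$ is a leading symbol too, unless it vanishes.

The theorems are proved in four steps:

(i) split \eqref{e1} into one condition for each pair, and solve it;

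(ii) use \eqref{e2} for an algebraic family of potentials where \eqref{e1} is too weak;

(iii) combine the pairs to find all leading symbols;

(iv) subtract known quantities and descend on the weight.

\section{Conditions on leading symbols}

Fix a pair $\alpha$ and drop the index, writing $x,v,W$. The components of $q,p$ along $e_\alpha^\perp$ will be called the {\it spectators} of $\alpha$. Put
\[
h=\tfrac12v^2,\qquad \ell=x^2v^2-(x\cdot v)^2,\qquad Xf=\{f,h\}=v\cdot\partial_xf,\qquad Rf=\{\ell,f\}.
\]
The derivations $X$ and $R$ commute, and both annihilate $h$ and $\ell$. Every polynomial is annihilated by a power of $X$. The real flow of $R$ rotates $x$ and $v$ in their plane, so it is periodic, and $R^2f=0$ implies $Rf=0$.

For every $z\in\C$ the polynomial $\ell-zv^2$ is irreducible. Indeed, as a quadric in $x$ it has coprime coefficients, and it is irreducible over $\C(v)$. Its rank is at least three except when $d=3$, $z=0$, and then its discriminant is $v^2$ up to a square.

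Throughout this section $f$ is a leading symbol.

\subsection{First order conditions}

Solvability conditions for \eqref{e1} are familiar from the theory of superintegrable systems \cite{PW}. We express them through the Abel transform
\[
\cA_s\varphi(c)=\int_0^1\varphi\big(c+\lambda^2(s-c)\big)\,d\lambda,\qquad 0<c\le s .
\]
Let $S$ be the sphere $a^2=s$ in $\R^d$. For $a,b\in S$ with $a\ne-b$, put $c=(s+a\cdot b)/2$. This is the squared distance from the origin to the chord $ab$.

\Proclaim{Lemma 3.1.}{Fix $s>0$, $j\ge0$ and the values of the spectators. Then
\begin{equation}\label{chord}
\cA_s[W'](c)\,RX^jf+2\cA_s[(\sigma W)'](c)\,X^{j+1}f ,
\end{equation}
evaluated at $(x,v)=(a,b-a)$, agrees on $S\times S$ with a polynomial in $a,b$.}

\Proof It suffices to treat $j=0$. Indeed, the assertion is linear in $f$ and is preserved by differential operators in the spectators. The operator $X$ differs from $p\cdot\partial_q$ by such an operator, and $p\cdot\partial_q$ takes leading symbols to leading symbols or to zero.

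Below, $\nu$ denotes a sufficiently large integer, and $D^\nu$ is the array of partial derivatives of order $\nu$.

{\it Separation of the pairs.} Put
\[
I_\beta(q,p)=\int_0^1W_\beta(|x_\beta+\lambda v_\beta|^2)\,d\lambda,\qquad \Lambda_\beta(a,b)=\{I_\beta,f\}(a,b-a),
\]
where for the moment $a,b$ are full configurations. By \eqref{e1} and \eqref{two}, the sum $\sum_\beta\Lambda_\beta$ is a polynomial in $a$ plus a polynomial in $b$, each with coefficients depending on the other variable. Hence $\sum_\beta D_a^\nu D_b^\nu\Lambda_\beta=0$ on the dense set of segments that avoid collisions.

Each $\Lambda_\beta$ is a polynomial in the spectators of $\beta$. We exploit this by Fr\'echet's method for functional equations. Let $\xi\in\R^d\times\R^d$. For each $\beta\ne\alpha$ choose $\epsilon_\beta\perp e_\beta$ with $\epsilon_\beta\cdot e_\alpha=1$, and let $\partial_\beta$ be the derivative in $(a,b)$ along $\xi\otimes\epsilon_\beta$. The operator $\prod_{\beta\ne\alpha}\partial_\beta^\nu$ annihilates every $\Lambda_\beta$ with $\beta\neq\alpha$. Therefore it annihilates $D_a^\nu D_b^\nu\Lambda_\alpha$. Each $\partial_\beta$ differs from the derivative $\partial_\xi$ along $\xi\otimes e_\alpha$ by a derivative in the spectators of $\alpha$, which acts nilpotently. So a fixed power of $\partial_\xi$ annihilates $D_a^\nu D_b^\nu\Lambda_\alpha$, for every $\xi$.

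Now freeze the spectators and regard $\Lambda=\Lambda_\alpha$ as a function of $a,b\in\R^d$. After enlarging $\nu$, we have
\[
D_a^\nu D_b^\nu\Lambda=0\qquad\text{whenever } 0\notin[a,b].
\]

{\it Restriction to the sphere.} For fixed $a\ne0$ the admissible $b$ form the complement of a ray, which is connected. So $D_a^\nu\Lambda$ is a polynomial in $b$. By interpolation in $b$, each of its coefficients is locally $D^\nu$ of a function of $a$. Such local functions differ by polynomials, and $\R^d\setminus0$ is simply connected. They can therefore be chosen globally, which gives
\[
\Lambda=\sum_{|\mu|<\nu}u_\mu(a)\,b^\mu+\sum_{|\mu|<\nu}u'_\mu(b)\,a^\mu
\]
with $u_\mu,u'_\mu$ smooth on $\R^d\setminus0$.

Expand $\Lambda$ on $S\times S$ in products of spherical harmonics of degrees $i,i'$. Only terms with $\min(i,i')<\nu$ occur. The map $f\mapsto\Lambda$ commutes with rotations of $(x,v)$, so also $|i-i'|\le\deg f$. The expansion is therefore finite, and $\Lambda$ is a polynomial on $S\times S$.

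{\it Evaluation.} Use the canonical variables $(y,v)$ with $y=x+v/2$. On $S\times S$ we have $y\cdot v=0$ and $y^2=c$. Differentiating $I=\int_{-1/2}^{1/2}W(|y+\tau v|^2)\,d\tau$ at such a point gives
\[
\partial_yI=2\cA_s[W']\,y,\qquad v^2\,\partial_vI=2\cA_s[(\sigma-c)W']\,v,
\]
while $\partial_y\ell=2v^2y$ and $\partial_v\ell=2cv$. Hence
\[
v^2\Lambda=\cA_s[W']\,Rf+\cA_s[(4c-2\sigma)W']\,Xf .
\]
Integration by parts gives $\cA_s[W+2(\sigma-c)W']=W(s)$. So the coefficient of $Xf$ equals $2\cA_s[(\sigma W)']-2W(s)$, and the lemma follows. \QED

Let $\cE$ be the space of functions on $(0,\infty)$ spanned by the polynomials and the functions
\[
(\sigma-z)^{-k-1/2},\qquad k\ge1,\quad z\in\C\setminus(0,\infty).
\]

\Proclaim{Lemma 3.2.}{If $\varphi\in\cE$ is not a polynomial, then $\cA_s\varphi$ is a rational function of $c$ with a pole at a point $z$ independent of $s$. If $\varphi$ is smooth and $\varphi\notin\cE$, then $\cA_s\varphi$ is not rational for any sufficiently large $s$.}

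\Proof The transform maps $(\sigma-s)^k$ to a nonzero multiple of $(c-s)^k$, and
\[
\cA_s[(\sigma-z)^{-3/2}]=\frac{(s-z)^{-1/2}}{c-z}\qquad\text{for } z\notin(0,s].
\]
Differentiating in $z$ produces poles of every order. This proves the first claim. It also shows that every rational function without poles in $(0,s]$ is the transform of a combination of these functions. By Abel's inversion formula, $\cA_s$ is injective. So if $\cA_s\varphi$ is rational for arbitrarily large $s$, then $\varphi$ is such a combination on each interval $(0,s]$. By analytic continuation it is the same combination each time, and $\varphi\in\cE$. \QED

\Proclaim{Proposition 3.3.}{{\rm(a)} If $W'\notin\cE$, then $Rf=0$. If in addition $\sigma W$ is not a polynomial, then $Xf$ is divisible by $\ell-zv^2$ for some $z\in\C$.

{\rm(b)} If $W=g\sigma^{-1/2}$ plus a polynomial, with $g\ne0$, then $Xf=0$ and $Rf$ is divisible by $\ell$.}

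\Proof We first make two observations about a polynomial $u(x,v)$.

1. Suppose $\varphi\notin\cE$, and $\cA_s\varphi\cdot X^ju$ is a polynomial on $S\times S$ for all $s$ and all $j\ge0$. Then $u=0$.

To see this, suppose $X^ju$ is nonzero on $S\times S$. Multiplying by its complex conjugate and averaging over $SO(d)$ expresses $\cA_s\varphi$ as a quotient of polynomials in $c$. By Lemma~3.2 this is impossible for large $s$. So all $X^ju$ vanish on an open part of the irreducible quadric $y\cdot v=0$, and hence on all of it. Every orbit of $X$ with $v^2\ne0$ meets this quadric, so $u=0$.

2. Suppose the same hypothesis holds with a non-polynomial $\varphi\in\cE$, and let $z$ be the pole in Lemma~3.2. Then $\ell-zv^2$ divides $u$.

Indeed, clear denominators and complexify $S\times S$. This shows that all $X^ju$ vanish where $y\cdot v=0$, $y^2=z$ and $v^2=4(s-z)$. Letting $s$ vary replaces the last condition by $v^2\ne0$. The orbits of $X$ through these points are dense in the hypersurface $\ell=zv^2$.

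(a) Suppose $Rf\ne0$, and let $j$ be maximal with $RX^jf\ne0$. The vector field $R$ is tangent to $S\times S$ and annihilates $c$. Applying it to \eqref{chord} shows that $\cA_s[W']\,u$ is a polynomial, where $u=R^2X^jf$. Also $Xu=0$. Observation~1 gives $u=0$, hence $RX^jf=0$, a contradiction.

So $Rf=0$, and only the second term of \eqref{chord} remains. Apply Observation~1 to $u=Xf$ if $(\sigma W)'\notin\cE$, and Observation~2 otherwise.

(b) Here $c\,\cA_s[W']$ is a polynomial and $(\sigma W)'\notin\cE$. Multiply \eqref{chord} by $c$. The argument of Observation~1 gives $Xf=0$. Then Observation~2 applies to $u=Rf$ with $z=0$. \QED

\subsection{Second order conditions}

It remains to treat the other potentials with $W'\in\cE$. They have the form
\begin{equation}\label{alg}
W=\text{polynomial}+\sum_{z}\sum_{k\ge0}c_{z,k}(\sigma-z)^{-k-1/2},
\end{equation}
and include $V=r^{-3}$. Since $\cE$ is invariant under scaling, all the $W_\beta$ have this form if one of them does. As in the work of Bruns and Painlev\'e, we use the complex singularities.

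\Proclaim{Proposition 3.4.}{Suppose $W$ has the form \eqref{alg}, with $c_{z,k}\ne0$ for some $(z,k)\ne(0,0)$. Then $Rf=Xf=0$.}

\Proof The function $U$ continues analytically along every complex path that avoids finitely many quadrics $x_\beta^2=\text{const}$. By Lemma~2.5(b), so do $F_{w-2}$ and $F_{w-4}$.

Fix $z$ as in the statement, with $k$ maximal. Continue to a small ball $B$ about a smooth point of $\Sigma=\{x^2=z\}$ that lies on none of the other quadrics. Write $U=W_o+U_e$, where $W_o$ consists of the terms of $W$ branched at $z$ and $U_e$ is holomorphic on $B$. Let $\gamma$ denote continuation once around $\Sigma$, so that $\gamma W_o=-W_o$.

The function $G_e=\frac12(1+\gamma)F_{w-2}$ satisfies $TG_e=\{U_e,\tilde f\}$. By Lemma~2.5(b) it is holomorphic on $B$. Hence $G_o=F_{w-2}-G_e$ is odd under $\gamma$ and satisfies $TG_o=\{W_o,\tilde f\}$.

Restrict attention to lines $q+\tau p$ that cross $\Sigma$ transversally. Along such a line $\sigma=x^2$ is a local coordinate, and $d\sigma=2u\,d\tau$ with $u=x\cdot v=(2h\sigma-\ell)^{1/2}$. Define
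\[
\chi(\sigma,h,\ell)=\int\frac{W_o\,d\sigma}{2u}
\]
by termwise integration in half-integer powers of $\sigma-z$. Then $T\chi=W_o$ and $\gamma\chi=-\chi$. The difference $G_o-\{\chi,\tilde f\}$ is constant along each line and odd under $\gamma$, so it is zero.

By \eqref{e2}, the function $G=\frac12(1+\gamma)F_{w-4}$ satisfies
\[
TG=\{W_o,\{\chi,\tilde f\}\}+\text{a function holomorphic on }B .
\]
The right side is single-valued. So $\gamma G-G$ is annihilated by $T$, and it is a polynomial by Lemma~2.5(a). It also equals the integral of the right side around a small circle in the line. The Jacobi identity gives
\[
2\{W_o,\{\chi,\tilde f\}\}=\{\{W_o,\chi\},\tilde f\}+T\{\chi,\{\chi,\tilde f\}\},
\]
and the last term integrates to zero because $\{\chi,\{\chi,\tilde f\}\}$ is single-valued. Free motion preserves the bracket. We conclude that $\{\rho,f\}$ is a polynomial, where $\rho=\Res\,\{W_o,\chi\}\,d\tau$.

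The operator $x\cdot\partial_v$ annihilates $\sigma$ and $\ell$ and takes $h$ to $u$. Hence $\{W_o,\chi\}\,d\tau=\partial_h\chi\,dW_o$. Integrating by parts,
\[
\rho=\frac12\Res_{\sigma=z}\frac{\sigma W_o^2\,d\sigma}{(2h\sigma-\ell)^{3/2}}
=\sum_{j=0}^{m-1}c_j\,h^j(2hz-\ell)^{-j-3/2},\qquad c_{m-1}\ne0 .
\]
Here $m$ is the order of the pole of $\sigma W_o^2$. It equals $2k+1$ if $z\ne0$, and $2k\ge2$ if $z=0$. In both cases $\rho_\ell\ne0$ and $\rho_h\ne0$.

Now $\{\rho,f\}$ is a rational multiple of $(zv^2-\ell)^{1/2}$, which is irrational. Being a polynomial, it must vanish:
\[
\rho_\ell\,Rf=\rho_h\,Xf .
\]
Suppose $Xf\ne0$, and let $j\ge1$ be maximal with $X^jf\ne0$. Applying $X^j$ to this equation gives $RX^jf=0$. Applying $RX^{j-1}$ gives $R^2X^{j-1}f=0$, so $RX^{j-1}f=0$. Applying $X^{j-1}$ then gives $X^jf=0$, a contradiction. Thus $Xf=0$, and so $Rf=0$. \QED

\section{Classification of conserved quantities}

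We now restore the pair indices. For $e,e'\in E$, define the matrix
\[
M(e,e')=\begin{pmatrix}v_e\cdot x_{e'}&v_e\cdot v_{e'}\\-x_e\cdot x_{e'}&-x_e\cdot v_{e'}\end{pmatrix}.
\]
Then $M(e,e)$ is trace-free, with determinant $\ell_e=x_e^2v_e^2-(x_e\cdot v_e)^2$. On trace-free matrices put $\langle A,B\rangle=-\frac12\tr AB$, so that $\langle A,A\rangle=\det A$.

For orthonormal $e_1,e_2$, write $M_{ab}=M(e_a,e_b)$, $J=\tr M_{12}$ and $Y=M_{12}-J/2$. The function $J$ generates the rotations of $E$ in the plane of $e_1,e_2$. For $e=\lambda e_1+\mu e_2$ we have
\begin{equation}\label{quartic}
M(e,e)=\lambda^2M_{11}+2\lambda\mu Y+\mu^2M_{22},\qquad \langle Y,Y\rangle=\det M_{12}-\tfrac14J^2 .
\end{equation}
The derivation $R_1=\{\ell_{e_1},\cdot\}$ annihilates $M_{11}$, $M_{22}$ and $\det M_{12}$, and satisfies
\begin{equation}\label{R1}
R_1M_{12}=-2M_{11}M_{12}.
\end{equation}

Along a real orbit of $R_1$, every polynomial is a trigonometric polynomial in the rotation angle $\theta$. The entries of $M_{12}$ contain only the harmonics $e^{\pm i\theta}$. Let $J=J_++J_-$ be the corresponding decomposition. Both terms are nonzero on generic orbits. By \eqref{quartic}:
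\begin{equation}\label{harm}
\begin{aligned}
&\text{the entries of $M(e,e)$ have harmonics of order at most $1$;}\\
&\text{the harmonics of $\ell_e$ of order $\pm2$ are $-\lambda^2\mu^2J_\pm^2$, and none is higher.}
\end{aligned}
\end{equation}

\Proclaim{Proposition 4.1.}{If a polynomial $f$ satisfies $R_\alpha f=0$ for all $\alpha$, then $f$ is a polynomial in $K_1,K_2,K_3,L,Q,P$.}

\Proof Expanding in $Q,P$, we may assume that $f$ does not involve them. Let $\cN$ be the set of functions that Poisson commute with $f$. It is closed under brackets and products, and it contains every function algebraic over it.

{\it Step 1.} Let $e_\alpha,e_\beta$ be distinct and not orthogonal. Take $e_1=e_\beta$ and $e_\alpha=\lambda e_1+\mu e_2$, so that $\lambda\mu\ne0$. The harmonics of $\ell_\alpha$ are combinations of the functions $R_1^j\ell_\alpha$ with coefficients depending on $\ell_\beta$. Hence they lie in $\cN$. By \eqref{harm}, $J_\pm\in\cN$, and so $J\in\cN$.

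The non-orthogonality graph is connected and the $e_\alpha$ span $E$, so these rotations generate $\mathfrak{so}(E)$. Thus $f$ is $SO(E)$-invariant, and $\ell_e\in\cN$ for every $e\in E$.

{\it Step 2.} Let $e_1,e_2$ be any orthonormal pair, and put $\eta=\langle M_{11},M_{22}\rangle$. The coefficients of $\ell_e$ as a quartic in $\lambda,\mu$ show that $\cN$ contains
\[
\langle M_{11},M_{11}\rangle,\quad\langle M_{11},Y\rangle,\quad 2\langle Y,Y\rangle+\eta,\quad\langle Y,M_{22}\rangle,\quad\langle M_{22},M_{22}\rangle .
\]
By \eqref{R1} it also contains
\[
\zeta=R_1\langle Y,M_{22}\rangle=\tr(M_{11}YM_{22})-J\eta .
\]
Now $(\zeta+J\eta)^2$ is a nonzero constant times the Gram determinant of $M_{11},Y,M_{22}$. Expressed through $\eta$ and the five functions above, this determinant is a cubic in $\eta$ with leading coefficient $\frac12$. So $\eta$ is algebraic over $\cN$, and $\eta\in\cN$. It follows that $\langle M(e,e),M(e',e')\rangle\in\cN$ for all $e,e'\in E$.

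{\it Step 3.} The entries of the matrices $M(e,e')$ span a Lie algebra $\mathfrak s\cong\mathfrak{sp}(2n,\C)$, where $n=\dim E$. Their values at a point of phase space form an element of
\[
\mathfrak s^*\cong\Lambda^2E\oplus(S^2E\otimes\mathfrak{sl}_2).
\]
The functions $K_i$ generate a group $SL_2$, which fixes the traces $J$ and conjugates the trace-free parts.

At a generic point the trace-free parts span $\mathfrak{sl}_2$. There the differentials on $\mathfrak s^*$ of the traces and of the scalar products span the annihilator of the $SL_2$-orbit. This annihilator consists of the $\xi\in\mathfrak s$ for which all $\{\xi,K_i\}$ vanish at the point. By Steps 1 and 2, $\{\xi,f\}$ vanishes at the point for every such $\xi$. Hence there are rational functions $f_1,f_2,f_3$ with
\begin{equation}\label{star}
\{\xi,f\}=\sum_if_i\,\{\xi,K_i\}\qquad\text{for all }\xi\in\mathfrak s .
\end{equation}

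{\it Step 4.} The three functionals $\xi\mapsto\{\xi,K_i\}$ are independent wherever $M_{11}$ and $M_{22}$ are linearly independent. The complementary set has codimension two. This is because $(x,v)\mapsto(x^2,x\cdot v,v^2)$ is equidimensional: it is homogeneous, and its zero fibre has dimension $2d-3$. So the $f_i$ are polynomials. The same independence shows that the $K_i$ are algebraically independent over $\C[L]$, since $\mathfrak s$ annihilates $L$.

We show by induction on the degree that a homogeneous polynomial satisfying \eqref{star} lies in $\C[L][K_1,K_2,K_3]$. On a generic $Sp(2n)$-orbit, $f$ is locally a function of the $K_i$, with partial derivatives $f_i$. So the $f_i$ also satisfy \eqref{star}, and they have lower degree. By induction they are polynomials in $L$ and the $K_j$, with $\partial f_i/\partial K_j=\partial f_j/\partial K_i$.

Choose such a polynomial $g$ with $\partial g/\partial K_i=f_i$. Then $f-g$ is $Sp(2n)$-invariant. The first fundamental theorem for the symplectic group \cite{Weyl} states that the invariants of $d$ vectors in $\C^{2n}$ are generated by their symplectic products. Here these products are the components of $L$. \QED

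\Proclaim{Proposition 4.2.}{If $r^2V(r)$ is not a polynomial in $r^2$, every leading symbol $f$ is a polynomial in $K_3,L,Q,P$.}

\Proof One of Propositions 3.3(a), 3.3(b) and 3.4 applies, and it is the same one for all pairs.

We first show that $R_\alpha f=0$. Only the case 3.3(b) needs an argument. There $f$ commutes with every $v_\alpha^2$, and hence by \eqref{span} with every $v_e\cdot v_{e'}$. Take $e_1=e_\alpha$ and a unit vector $e_2\perp e_1$ in $E$. Put $\delta=\{\,\cdot\,,v_1\cdot v_2\}$. This is a locally nilpotent derivation, with $\delta f=0$ and
\[
\delta^2\ell_\alpha=2\big(v_1^2v_2^2-(v_1\cdot v_2)^2\big)\ne0 .
\]
Therefore $\delta^2R_\alpha f=\{\delta^2\ell_\alpha,f\}=0$. So $R_\alpha f$ has degree at most one along the flow of $\delta$, while its divisor $\ell_\alpha$ has degree two. This forces $R_\alpha f=0$.

Proposition~4.1 now applies, and it gives
\begin{equation}\label{Xf}
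X_\alpha f=2f_1\,x_\alpha\cdot v_\alpha+f_2\,v_\alpha^2,\qquad f_i=\partial f/\partial K_i .
\end{equation}
In every case $X_\alpha f$ is divisible by $\ell_\alpha-zv_\alpha^2$ for some $z$. Choose $\beta\ne\alpha$ with $e_\beta\cdot e_\alpha\ne0$, and follow a generic real orbit of $R_\beta$. The $f_i$ are constant along it. By \eqref{harm}, the function \eqref{Xf} has harmonics of order at most one, while its divisor has nonzero harmonics of both orders $\pm2$. Hence $X_\alpha f=0$.

Finally, the ratios $x_\alpha\cdot v_\alpha/v_\alpha^2$ are different functions for different $\alpha$. So \eqref{Xf} gives $f_1=f_2=0$. \QED

\noindent{\it Proof of Theorems 2.2 and 2.3.} Let $F$ be a formal conserved quantity with highest weight $w$ and leading symbol $f$.

The leading symbols of the quantities \eqref{galilei} are $\frac12K_3,L,P,Q$. Those of \eqref{jacobi} are $K_2,K_1$. The leading symbol of a product is the product of the leading symbols, also for $\hbar\ne0$, because the corrections to the product have lower weight.

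In the setting of Theorem~2.2, Proposition~4.2 therefore supplies a polynomial in the quantities \eqref{galilei} with leading symbol $f$. In the setting of Theorem~2.3 we have $W_\alpha'\notin\cE$. Propositions 3.3(a) and 4.1 then supply such a polynomial in \eqref{galilei} and \eqref{jacobi}. Subtracting it from $F$ lowers the highest weight. A nonzero formal conserved quantity has highest weight at least zero, so the process ends. This proves both theorems for formal quantities.

Now let $F$ be smooth in $t$ and of degree $k$ in $p$. By Lemma~2.5(a), the formal conserved quantities of degree at most $k$ in $p$ form a finite-dimensional space. We have just seen that they are polynomials in $t$. So a fixed power $\partial_t^m$ annihilates them all. The Taylor series of $F$ about any time lies in this space. Hence $\partial_t^mF=0$, and $F$ equals its Taylor series. \QED

\noindent{\it Proof of Corollary 2.4.} If $F$ does not involve $Q,P$, the descent uses only $H_E$ and $L$. For $d=3$, the function $K_3$ and the three components of $L$ are algebraically independent, and their degrees in $p$ are $2,1,1,1$. The number of monomials of degree $w$ is $\sum_{0\le j\le w/2}\binom{w-2j+2}{2}$, which is the stated number. \QED

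\section{Particular interactions}

\subsection{Potentials covered by the classification}

Proposition~3.3(a) applies to the Lennard-Jones, Yukawa, Morse, Gaussian and logarithmic potentials, and to every smooth nonzero potential of finite range. Its proof treats each pair by itself. So Theorem~2.2 remains true with a different potential for each pair, provided that each satisfies $W_\alpha'\notin\cE$ and $\sigma W_\alpha$ is not a polynomial.

Proposition~3.4 applies to $r^{-3},r^{-5},\dots$ and to the softened potential $(r^2+\epsilon^2)^{-1/2}$.

Proposition~3.3(b) applies to the Newton and Coulomb potentials. Consider the spinless Coulomb Hamiltonian of three or more charged particles, or of two or more electrons about a fixed nucleus. After removal of the centre of mass, every differential operator commuting with it is a polynomial in the Hamiltonian and the angular momentum. The Runge--Lenz vector of a single pair satisfies the conclusion of Proposition~3.3(b). It is the derivation $\delta$ in the proof of Proposition~4.2, which requires a third particle, that excludes it.

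If $V$ is real analytic, the theorems also hold for quantities defined only on a small ball in $\cQ$. Indeed, $\cQ$ is simply connected, so Lemma~2.5(b) extends the components $F_w$ to $\cQ$ one after another.

\subsection{Necessity of the hypotheses}

The condition on $V$ in Theorem~2.2 cannot be omitted, and $r^{-2}$ is not the only reason.

For $V=r^2$ the equations of motion are linear, and the energy of each normal mode is conserved. For $V=ar^2+br^{-2}$ and $g_{ij}=m_im_j$, the function $K_1(K_3+2U_b)-K_2^2$ is conserved, where $U_b$ is the inverse square part of $U$. For three identical particles with $V=r^4$, the potential energy is invariant under $SO(E)$, so $J$ is conserved.

The Runge--Lenz vector shows that $N\ge3$ is needed. The Calogero--Moser system with $V=1/\sinh^2r$ shows that the theorem fails for $d=1$. Finally, some restriction on the dependence on $p$ is essential. For decaying potentials the asymptotic velocities are smooth integrals on an open set of scattering orbits \cite{FKM}.

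\section{Concluding remarks}

We have determined the conserved quantities of all degrees for three or more classical or quantum particles in dimension at least three, for every nonconstant central pair potential of subquadratic growth. Such a system has no hidden integrals polynomial in the momenta and no hidden differential symmetries, apart from Jacobi's for the inverse square law. The result can be compared with other classifications in which the order is unrestricted, such as those for massless fields \cite{AP} and for the incompressible Euler equations \cite{Shevyakov}.

Several cases are not settled here. The planar problem is excluded because we used the simple connectivity of $\R^d\setminus0$ and the irreducibility of $\ell$. When $r^2V$ is a polynomial in $r^2$, we have treated only the inverse square law. The examples in Sec.~V show that in the remaining cases the answer depends on the masses and couplings. We also do not treat integrals that are rational or algebraic in the momenta, which the Bruns--Painlev\'e theorem covers for Newton's law. Lastly, for particles on a curved space the first step of the method needs to be reconsidered, since Killing tensors need not factorize even on a symmetric space \cite{MN}.

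\end{document}
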